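# Acoustic and electromagnetic scattering by a strictly convex body at a cost independent of the frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider plane-wave scattering by a smooth strictly convex obstacle that is sound-soft or sound-hard in $\mathbb R^d$, or perfectly conducting in $\mathbb R^3$. For analytic boundaries, we give a fully discrete method that computes the Cauchy data and the far field to accuracy $\varepsilon$ in a number of operations polynomial in $\log(k/\varepsilon)$, where $k$ is the wavenumber. For the Cauchy data in $L^2$, the cost is polynomial in $\log(1/\varepsilon)$, uniformly in $k$. The proof rests on new Gevrey bounds for the envelope of the scattered field, continued to complex distances from the boundary.

## 1. Introduction

### 1.1 The problem

Let $\mathcal O\subset\mathbb R^d$, $d\ge2$, be a compact convex body. Assume that its boundary $\Gamma$ is $C^\infty$ with positive principal curvatures, and let $\nu$ be the outward normal. We call $\Gamma$ *Gevrey-$s$*, $s\ge1$, if it has local parametrizations whose $n$-th derivatives are $O(C^nn!^s)$. Thus $s=1$ means analytic.

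The total field is $u=u_0e^{ik\alpha\cdot x}+u^{sc}$, where $|\alpha|=|u_0|=1$ and $u^{sc}$ is a radiating solution of $(\Delta+k^2)u^{sc}=0$ outside $\mathcal O$. We treat three cases.

- **(D)** $u$ is scalar and $u=0$ on $\Gamma$.
- **(N)** $u$ is scalar and $\partial_\nu u=0$ on $\Gamma$.
- **(M)** $d=3$ and $u$ is the electric field, with $u_0\cdot\alpha=0$, $\operatorname{div}u=0$, and $\nu\times u=0$ on $\Gamma$.

Each problem has a unique solution [8], which is smooth up to $\Gamma$ by elliptic regularity. We want the Cauchy data $\mathcal D=(u,k^{-1}\nabla_xu)|_\Gamma$, which give the surface current. We also want the far field, which up to a normalizing factor is
$$u^\infty(\vartheta)=-\int_\Gamma(\partial_\nu u^{sc}+ik\,\vartheta\cdot\nu\,u^{sc})\,e^{-ik\vartheta\cdot y}\,dS(y),\qquad|\vartheta|=1 .$$

Can $\mathcal D$ be computed to any prescribed accuracy at a cost that stays bounded as $k\to\infty$? This goal was set out by Bruno, Geuzaine, Monro and Reitich [4], and it is the theme of the survey [6]. The companion problem of proving $k$-explicit derivative bounds for envelopes, in acoustic and electromagnetic scattering in two and three dimensions, is Open Problem 1 of [7], where it is posed for general obstacles.

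### 1.2 Previous results

*Two dimensions.* For (D), Domínguez, Graham and Smyshlyaev [10] proved that about $k^{1/9}$ unknowns suffice. Ecevit–Özen [13] and Ecevit–Eruslu [12] reduced this to $O(k^\eta)$ for every $\eta>0$, with superalgebraic convergence. Ecevit [11] obtained a $k$-independent number of unknowns by building asymptotic terms into the method.

Anand, Boubendir, Ecevit and Lazergui [2] proved the analogous results for (N). They assume that a coercive formulation exists and, for $k$-independence, that the asymptotic terms are available. These theorems count unknowns. Quadrature for the oscillatory matrix entries is analysed in [9]. For sound-soft convex polygons, polylogarithmically many unknowns suffice [18].

*Three dimensions.* Phase extraction with meshes of width about $k^{-1/3}$ goes back to [1]. Bruno–Geuzaine [3] and Ganesh–Hawkins [15] gave efficient acoustic algorithms. To my knowledge, no three-dimensional method has been proved to reach every prescribed accuracy in $k^{o(1)}$ operations, for any of (D), (N), (M). The rigorous theory of standard $hp$ finite elements, for example [14], uses of order $k^d$ unknowns.

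*Regularity.* The analyses for smooth obstacles rest on the expansion of Melrose and Taylor [21], which holds in all dimensions. See [23] for Maxwell's equations. The expansion does not control how the constants depend on the order of differentiation, so it does not give exponential convergence.

### 1.3 New results

Let $\mathbb S$ be the unit sphere, and let $y(\omega)\in\Gamma$ be the point with normal $\omega\in\mathbb S$. We work in exact arithmetic. Unit cost is charged for an arithmetic operation, an elementary function, or an evaluation of $y$ and its first two derivatives. Gauss nodes and weights are regarded as tabulated.

**Theorem A.** *There is $k_0=k_0(\mathcal O)$ such that the following hold in cases (D), (N), (M), for all $k\ge k_0$, all $\alpha,u_0$, and $0<\varepsilon<1/2$. Suppose first that $\Gamma$ is Gevrey-$s$.*

*(a) The method of §5 computes $\mathcal D$ with error at most $\varepsilon$ in $L^\infty(\Gamma)$. It uses $O(\log^{3sd+2}(k/\varepsilon))$ unknowns and $O(\log^{9sd+6}(k/\varepsilon))$ operations, including quadrature and the linear solve.*

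*(b) For any $\vartheta$, a further $O(\log^{12sd+1}(k/\varepsilon))$ operations give $u^\infty(\vartheta)$ with absolute error at most $\varepsilon$.*

*(c) $\mathcal D$ can be computed with error at most $\varepsilon$ in $L^2(\Gamma)$ in $O(\log^{9sd+6}(1/\varepsilon))$ operations, uniformly in $k$.*

*If $\Gamma$ is only $C^\infty$, then for every $\eta>0$ the costs are $O_\eta((k/\varepsilon)^\eta)$ in (a) and (b), and $O_\eta(\varepsilon^{-\eta})$ in (c). Implied constants depend only on $\mathcal O$ and on $s$ or $\eta$.*

Part (c) uses the method of (a) when $k\le C\varepsilon^{-7}$, and an explicit formula otherwise. The exponents are not optimized, and no claim is made about practical running times.

To state the regularity theorem, rotate so that $\alpha$ is the first coordinate vector. Put
$$\mu=\alpha\cdot\omega=\omega_1,\qquad W=k^{-1/3}+|\mu|,\qquad\phi=\alpha\cdot y(\omega).$$
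The shadow boundary is $\{\mu=0\}$. Define the *envelope*
$$w(\omega,z)=e^{-ik\phi(\omega)}\,u^{sc}(y(\omega)+z\omega).$$
Lemma 1 continues it to the sector $\mathcal S=\{te^{i\theta}:t\ge0,\ \pi/6\le\theta\le\pi/3\}$.

For $i<j$, consider the rotation field $D=\omega_i\partial_j-\omega_j\partial_i=(\Omega\omega)\cdot\nabla$, where $\Omega$ is an antisymmetric matrix. Put $Z=D$ in cases (D) and (N), and $Z=D-\Omega$ in case (M). We say $Z$ has *type X* if $i=1$, and *type Y* otherwise. Fields of type Y annihilate $\mu$. For a word $I$ in these operators, $Z^I$ is their product, $|I|$ is the length, and $|I|_X$ is the number of letters of type X.

A sequence $\mathsf C_n$ is *admissible* if it depends only on $\mathcal O$ and, when $\Gamma$ is Gevrey-$s$, satisfies $\mathsf C_n\le C^{n+1}n!^{3s}$.

**Theorem B.** *There are $k_0$, $A$ and an admissible sequence such that, for $k\ge k_0$ and every word $I$,*
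$$|Z^Iw|+|Z^I\partial_zw|\le\mathsf C_{|I|}\,k^A\,W^{-|I|_X}\qquad\text{on }\mathbb S\times\mathcal S .$$

At $z=0$ and for a fixed order, the acoustic bound follows from [21], with a better power of $k$. The bound for complex $z$ and the control of $\mathsf C_n$ are new. The exponent 3 for analytic boundaries agrees with Lebeau's Gevrey-3 theory of diffraction [20].

### 1.4 Method and credit

The starting point is the key idea of [2] and its predecessors. One extracts the incident phase, shows that each derivative of the envelope costs a factor $W^{-1}$, and approximates on a mesh graded towards the shadow boundary.

We apply this idea on the complex extension $\{y(\omega)+z\omega\}$ of the boundary. There the envelope solves a local, coercive problem with non-oscillatory coefficients, so the Galerkin matrix contains no oscillatory integrals. Coercivity also gives the derivative bounds directly, without a parametrix.

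Complex scaling up to a convex boundary, and the resulting lower bound of order $k^{4/3}$, come from the study of resonances by Hargé–Lebeau [17] and Sjöstrand–Zworski [22]. Jin [19] treats other boundary conditions. Phase extraction in finite element methods appears in [16]. Geometric meshes and commutation with rotation fields are classical.

**Conventions.** The constants $c,C,A>0$ depend only on $\mathcal O$ (and $s$). They and the admissible sequences may change from line to line. We enlarge $k_0$ finitely many times.

We use two standard facts. Gevrey classes are closed under products, reciprocals, composition and inversion of maps. A product of $n$ first-order operators with uniformly Gevrey-$\sigma$ coefficients, applied to a Gevrey-$\sigma$ function, is $O(C^nn!^\sigma)$.

## 2. The envelope equation

From now on, $\nabla$ and $\operatorname{div}$ are taken on $\mathbb S$ and act componentwise in case (M). The map $R=dy(\omega)$ is symmetric and positive definite on $T_\omega\mathbb S$. After a dilation, its eigenvalues lie in $[c,1]$. With $\alpha_T=\alpha-\mu\omega$, we have $\nabla\phi=R\alpha_T$.

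**Lemma 1.** *The function $w$ extends smoothly to $\mathbb S\times\{|\arg z|\le2\pi/5\}$, including $z=0$, and is holomorphic in $z$ in the interior. For fixed $k$, all its derivatives decay exponentially in $\mathcal S$. For $z\in\mathcal S$ with $|z|\ge1$,*
$$|w|+|\nabla w|+|w_z|\le Ck^Ae^{-ck|z|}\sup_{\mathbb S}\big(|w|+|w_z|\big)\big|_{z=0}.\tag{1}$$

*Proof.* Let $x'\in\mathcal O$, $r=|y(\omega)-x'|$ and $z=te^{i\theta}$. The squared distance from $y(\omega)+z\omega$ to $x'$ continues to
$$\rho^2=r^2+2z\,\omega\cdot(y(\omega)-x')+z^2 .$$
By convexity, $0\le\omega\cdot(y-x')\le r$. Hence $\arg\rho^2$ lies between $0$ and $2\theta$, and $\operatorname{Re}(e^{-i\theta}\rho^2)\ge(r^2+t^2)\cos\theta$. So the principal root $\rho$ is holomorphic in $z$, and $|\rho|\asymp r+t$. For $z\in\mathcal S$ we have $2\operatorname{Re}\rho\operatorname{Im}\rho\ge t^2\sin2\theta$, so $\operatorname{Im}\rho\ge ct$ when $t\ge1$.

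Extend $u^{sc}$ smoothly into $\mathcal O$. The extension is radiating, so it equals $\Phi_k*f$. Here $\Phi_k$ is the outgoing fundamental solution, and $f$ is smooth and supported in $\mathcal O$. Substitute $\rho$ for the distance in this convolution.

Each derivative of the kernel has at most a power singularity at $\rho=0$, whereas $f(x')=O(r^j)$ for every $j$. This gives smoothness up to $z=0$. The large-argument bounds for Hankel functions contain the factor $e^{-k\operatorname{Im}\rho}$, which gives the decay. The same substitution in Green's representation formula gives (1). ∎

In the coordinates $y(\omega)+z\omega$ with $z>0$, the Euclidean metric is $dz^2+|(R+z)d\omega|^2$. Put
$$G=(R+z)^{-2},\qquad H=\operatorname{tr}(R+z)^{-1},\qquad\beta_0=G\nabla\log\det(R+z),\qquad\beta_1=G\nabla\phi,$$
$$\gamma=\operatorname{div}\beta_1+\beta_0\cdot\nabla\phi,\qquad q=(1+z)\,\alpha_T\cdot(2R+z)G\alpha_T .$$
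Then $\Delta=\partial_z^2+H\partial_z+\operatorname{div}G\nabla+\beta_0\cdot\nabla$, and
$$Q:=1-G\nabla\phi\cdot\nabla\phi=\mu^2+\frac z{1+z}\,q .$$
Conjugating by $e^{ik\phi}$ and continuing analytically gives $Pw=0$, where
$$Pf=-f_{zz}-Hf_z-\operatorname{div}(G\nabla f)-(2ik\beta_1+\beta_0)\cdot\nabla f-ik\gamma f-k^2Qf .$$

All three boundary conditions have the form $\Pi u=0$, $(1-\Pi)(\partial_\nu u+hu)=0$, with

- $\Pi=1$ and $h=0$ in case (D);
- $\Pi=0$ and $h=0$ in case (N);
- $\Pi=1-\omega\omega^T$ and $h=\operatorname{tr}R^{-1}$ in case (M).

In case (M), the second condition is $\operatorname{div}u=0$ on $\Gamma$, given that the tangential part of $u$ vanishes there. Thus, at $z=0$,
$$\Pi(w+u_0)=0,\qquad(1-\Pi)\big(w_z+hw+(ik\mu+h)u_0\big)=0.\tag{2}$$
The Cauchy data are recovered from the values at $z=0$ by
$$u=e^{ik\phi}(u_0+w),\qquad\nabla_xu=e^{ik\phi}\big(ik\alpha\otimes u_0+ik\alpha_T\otimes w+R^{-1}\nabla w+\omega\otimes w_z\big).\tag{3}$$

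## 3. A coercive formulation

Fix $\theta\in[\pi/6,\pi/3]$. All estimates below are uniform in $\theta$. Write
$$\zeta=e^{i\theta},\qquad z=\zeta t,\qquad\tau=\frac t{1+t},\qquad m=\frac{1+z}{1+t}.$$
Then $|m|\le1$, $\operatorname{Re}m\ge1/2$ and $\operatorname{Im}m\ge\tau/2$. Let $\|\cdot\|$ be the norm of $L^2(\mathbb S\times(0,\infty),d\omega\,dt)$, and define
$$N(f)^2=\|f_t\|^2+k^2\|\tau^{1/2}f\|^2+k^{4/3}\|f\|^2+k^{-2/3}\|(1+t)^{-1}\nabla f\|^2 .$$
We have the trace bound
$$\|f(\cdot,0)\|_{L^2(\mathbb S)}^2\le2\|f\|\|f_t\|\le2k^{-2/3}N(f)^2.\tag{4}$$
Let $V=\{f:N(f)<\infty,\ \Pi f(\cdot,0)=0\}$, and let $\|\cdot\|_*$ be the dual norm. Define
$$\begin{aligned}a(f,\psi)={}&\iint\Big[\zeta^{-2}f_t\,(m\bar\psi)_t+mG\nabla f\cdot\nabla\bar\psi\\&\qquad-m\big(\zeta^{-1}Hf_t+(2ik\beta_1+\beta_0)\cdot\nabla f+ik\gamma f+k^2Qf\big)\bar\psi\Big]-\zeta^{-1}\int_{\mathbb S}hf\bar\psi\big|_{t=0}.\end{aligned}$$
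For smooth decaying $f$, integration by parts gives
$$a(f,\psi)=\iint m(Pf)\bar\psi-\zeta^{-1}\int_{\mathbb S}(f_z+hf)\bar\psi\big|_{t=0}.\tag{5}$$
Put $\chi(t)=\max(1-t,0)$ and $v=w+\chi u_0$. By (2) and (5), $v\in V$ and
$$a(v,\psi)=F(\psi):=a(\chi u_0,\psi)+\zeta^{-1}\int_{\mathbb S}(ik\mu+h)u_0\bar\psi\big|_{t=0}\qquad(\psi\in V).\tag{6}$$

**Lemma 2.** *For $k\ge k_0$ and $f,\psi\in V$,*
$$|a(f,f)|\ge cN(f)^2,\qquad|a(f,\psi)|\le Ck^{2/3}N(f)N(\psi).$$

*Proof.* The coefficients $H,\gamma,q$ are bounded, and $G,\beta_0,\beta_1$ are $O((1+t)^{-2})$. The upper bound follows term by term.

For the lower bound, put $g=e^{ik\phi}f$, so that $N(g)\asymp N(f)$. Write $\tilde\nabla=(1+t)^{-1}\nabla$. Undoing the conjugation gives $a(f,f)=a_0+a_1$, where
$$a_0=\iint m\big(\zeta^{-2}|g_t|^2+G\nabla g\cdot\nabla\bar g-k^2|g|^2\big),$$
$$|a_1|\le C\big(\|g_t\|+\|\tilde\nabla g\|\big)\|g\|\le Ck^{-1/3}N(g)^2 .$$
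We have $-\operatorname{Im}(m\zeta^{-2})=(\sin2\theta+t\sin\theta)/(1+t)\ge1/2$. For each eigenvalue $r\in[c,1]$ of $R$,
$$-\operatorname{Im}\frac m{(r+z)^2}=\frac{(2r-r^2)t\sin\theta+t^2\sin2\theta+t^3\sin\theta}{(1+t)|r+z|^4}\ge\frac{c\tau}{(1+t)^2}.\tag{7}$$
Therefore
$$E:=\|g_t\|^2+\|\tau^{1/2}\tilde\nabla g\|^2+k^2\|\tau^{1/2}g\|^2\le C|a_0| .$$

Now use the elementary inequality
$$\int_0^\delta|g|^2\,dt\le2\int_\delta^{2\delta}|g|^2\,dt+2\delta^2\int_0^{2\delta}|g_t|^2\,dt$$
with $\delta=k^{-2/3}$. Since $\tau\ge\delta/2$ for $t\ge\delta$, it gives $k^{4/3}\|g\|^2\le CE$.

Finally, $(1+t)^2m(r+z)^{-2}=r^{-2}+O(\tau)$. Hence
$$\operatorname{Re}a_0\ge\|\tilde\nabla g\|^2-CE-k^2\|g\|^2\ge\|\tilde\nabla g\|^2-Ck^{2/3}E .$$
So $N(g)^2\le C|a_0|$, and $a_1$ is absorbed for large $k$. ∎

## 4. Proof of Theorem B

### 4.1 Differentiating the equation

Each $Z$ preserves the condition $\Pi f(\cdot,0)=0$. In case (M) this holds because $Z(g\omega)=(Dg)\omega$ for scalar $g$. By Lemma 1,
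$$v\in V^\infty:=\{f:Z^If\in V\text{ for all }I\}.$$
Write $f_I=Z^If$. The rotation fields span the tangent spaces of $\mathbb S$, so $|\nabla f|\le C(|f|+\sum_Z|Zf|)$.

Consider the functions and tensor fields
$$\mu,\quad\mu^2,\quad h,\quad H,\quad\gamma,\quad q,\quad\operatorname{div}G,\quad(1+z)^2G,\quad(1+z)^2\beta_0,\quad(1+z)^2\beta_1 .$$
The matrix $(R+z)/(1+z)$ and its inverse are bounded uniformly in $z\in\mathcal S$. So these fields are smooth on $\mathbb S$ uniformly in $z$, and uniformly Gevrey-$s$ if $\Gamma$ is.

Let $c_0=1$. For $j\ge1$, let $c_j\ge1$ bound all their $j$-fold Lie derivatives along the fields $D$. For $n\ge1$, choose $b_n\ge2$ with
$$\binom njc_j\le b_n^{\,j}\qquad(0\le j\le n).\tag{8}$$
In the Gevrey case $c_j\le C^jj!^s$, so we may take $b_n=Cn^s$.

Fix a maximal word length $n_*$, and put
$$b=b_{n_*},\qquad\lambda=Mb .$$
Here $M$ is a large constant depending only on $\mathcal O$. The constants $C$ in the absorption arguments below are independent of $n_*$ and $M$.

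Let $a^J$ be the form $a$ with each coefficient replaced by its Lie derivative along the word $J$. Rotation invariance of $d\omega$ gives
$$a(Zf,\psi)+a(f,Z\psi)+a^Z(f,\psi)=0,$$
and the same identity holds for each $a^J$. So if $f\in V^\infty$ solves $a(f,\cdot)=\mathcal F$, then by induction
$$\sum_{J\subset I}a^J(f_{I\setminus J},\psi)=\mathcal F^I(\psi)\qquad(\psi\in V^\infty).\tag{9}$$
The sum runs over subsets of the positions in $I$. The functionals are defined by $\mathcal F^\emptyset=\mathcal F$ and $\mathcal F^{ZI}(\psi)=-\mathcal F^I(Z\psi)$.

As in Lemma 2,
$$|a^J(f,\psi)|\le Cc_{|J|}k^{2/3}N(f)N(\psi).\tag{10}$$
The vectors $Z^Iu_0$ are constant and have length at most 1, so $N(\chi Z^Iu_0)\le Ck$. Leibniz's rule, (8) and (10) then give
$$\|F^I\|_*\le Ck^2b^{|I|}\qquad(|I|\le n_*).\tag{11}$$

**Lemma 3.** *Suppose that $f\in V^\infty$, $a(f,\cdot)=\mathcal F$, and $\|\mathcal F^I\|_*\le B(\lambda k^{2/3})^{|I|}$ for $|I|\le n_*$. Then $N(f_I)\le CB(\lambda k^{2/3})^{|I|}$ for $|I|\le n_*$.*

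*Proof.* Let $T=\max_{|I|\le n_*}N(f_I)(\lambda k^{2/3})^{-|I|}$. Take $\psi=f_I$ in (9). Lemma 2, (8) and (10) give
$$T\le CB+CTk^{2/3}\sum_{j\ge1}\Big(\frac b{\lambda k^{2/3}}\Big)^j\le CB+\frac CM\,T .$$
The last term is absorbed for large $M$. ∎

### 4.2 The scale $k^{-1/3}$

Give letters of type X the weight $\Lambda_X=\lambda^2k^{1/3}$, and letters of type Y the weight $\Lambda_Y=\lambda^3$. Let $\Lambda^I$ be the product of the weights in $I$.

**Lemma 4.** *For $|I|\le n_*$, we have $N(v_I)\le Ck^2\Lambda^I$.*

*Proof.* If $k\le\lambda^3$, then $\lambda k^{2/3}\le\min(\Lambda_X,\Lambda_Y)$, and the claim follows from Lemma 3 and (11). So assume $k\ge\lambda^3$. Then $\Lambda_X\ge\Lambda_Y$. Put
$$T=\max_{|I|\le n_*}|a(v_I,v_I)|^{1/2}/\Lambda^I .$$
Let $f=v_K$ with $|K|<n_*$. Lemma 2, applied to $f$ and to each $Zf$, gives
$$N(f)\le C\Lambda^KT,\qquad\|f\|\le Ck^{-2/3}\Lambda^KT,\qquad\|\nabla f\|\le C\lambda^2k^{-1/3}\Lambda^KT.\tag{12}$$
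Isolate the term containing $\mu^2$ in $a(f,f)$, and use $\operatorname{Re}m\ge1/2$. This gives
$$k^2\|\mu f\|^2\le C\big(|a(f,f)|+N(f)^2+\|\nabla f\|^2+k\|\nabla f\|\|f\|\big).$$
Since $\lambda^4k^{-2/3}\le\lambda^2$, we obtain the key estimate
$$k\|\mu f\|\le C\lambda\,\Lambda^KT.\tag{13}$$

Now let $J\subset I$ with $j=|J|\ge1$, and take $K=I\setminus J$. We claim that
$$|a^J(f,\psi)|\le C\,2^jc_j\,\lambda^{2-3j}\Lambda^IT\,N(\psi).\tag{14}$$
The terms of $a^J$ other than the one containing $D^J(\mu^2)$ are bounded by
$$Cc_j\big(N(f)+k^{1/3}\|\nabla f\|\big)N(\psi)\le Cc_j\lambda^2\Lambda^KT\,N(\psi).$$
They satisfy (14) because $\Lambda^J\ge\lambda^{3j}$. For the remaining term, $k^2\iint mD^J(\mu^2)f\bar\psi$, there are three cases.

- If $|J|_X=0$, it vanishes.
- If $|J|_X=1$, then $D^J(\mu^2)=2\mu D^J\mu$ and $|D^J\mu|\le1$. By (13), the term is at most $C\lambda k^{1/3}\Lambda^KTN(\psi)$. In this case $\Lambda^J=k^{1/3}\lambda^{3j-1}$.
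- If $|J|_X\ge2$, then $|D^J(\mu^2)|\le2^j$. By (12), the term is at most $C2^jk^{2/3}\Lambda^KTN(\psi)$. In this case $\Lambda^J\ge k^{2/3}\lambda^{3j-2}$.

This proves (14). Take $\psi=v_I$ in (9) and use (8), (11), (14) and Lemma 2. We get
$$T\le Ck^2+CT\lambda^2\sum_{j\ge1}(2b/\lambda^3)^j\le Ck^2+\frac CM\,T .$$
Hence $T\le Ck^2$. ∎

### 4.3 The scale $W$

Let $n\ge1$ and take $n_*=3n+d$. Write $H^1_t=H^1(0,\infty)$. Lemma 4 and the Sobolev embedding on $\mathbb S$ give
$$\sup_\omega\|v_I(\omega,\cdot)\|_{H^1_t}\le C(k\lambda)^A\Lambda^I\qquad(|I|\le3n).\tag{15}$$
We claim that
$$\|v_I(\omega,\cdot)\|_{H^1_t}\le C^{n+1}(k\lambda)^A\lambda^{3|I|}W^{-|I|_X}\qquad(|I|\le n).\tag{16}$$

Fix $\omega$ and put $\xi=k^{1/3}|\mu|/\lambda$. If $\xi\le1$, then $\Lambda_X\le2\lambda^3/W$, and (16) follows from (15).

Suppose that $\xi>1$. For functions of $t$ alone, define
$$N_\omega(f)^2=\int_0^\infty\big(|f_t|^2+k^2(\mu^2+\tau)|f|^2\big)\,dt,\qquad a_\omega(f)=\int_0^\infty m\big(\zeta^{-2}|f_t|^2-k^2Q|f|^2\big)\,dt .$$
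By (7), $\operatorname{Im}(mQ)\ge\operatorname{Im}m\ge\tau/2$. So $-\operatorname{Im}a_\omega(f)$ controls $\int(|f_t|^2+k^2\tau|f|^2)$. Since $Q=\mu^2+O(\tau)$ and $\operatorname{Re}m\ge1/2$, it follows that
$$|a_\omega(f)|\ge cN_\omega(f)^2 .$$
We also have
$$\|f\|_{L^2_t}\le\frac{N_\omega(f)}{k|\mu|},\qquad|f(0)|^2\le\frac{2N_\omega(f)^2}{k|\mu|},\qquad\|f\|_{H^1_t}\le N_\omega(f)\le2k\|f\|_{H^1_t}.$$

Apply (9) to $v$ with $\psi=gv_I$, where $g\in C^\infty(\mathbb S)$ is arbitrary. Integrate the terms containing $\nabla\bar\psi$ by parts on $\mathbb S$. No derivative then falls on $g$. So the identity holds at each fixed $\omega$, with integration in $t$ only.

Keep $a_\omega(v_I)$ on the left. By the three cases in Lemma 4, $|D^J(\mu^2)|\le2^{|J|}|\mu|^{2-|J|_X}$. For $|I|\le3n-2$ we obtain
$$\begin{aligned}N_\omega(v_I)\le{}&Ck^2b^{|I|}+C\sum_{\emptyset\ne J\subset I}2^{|J|}c_{|J|}|\mu|^{-|J|_X}N_\omega(v_{I\setminus J})\\&+C\sum_{J\subset I}c_{|J|}\Big(\frac1{k\mu^2}\max_{|K|\le1}N_\omega(Z^Kv_{I\setminus J})+\frac1{k^2\mu^2}\max_{|K|\le2}N_\omega(Z^Kv_{I\setminus J})\Big).\end{aligned}\tag{17}$$
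The first term comes from $F^I$, and the first sum comes from derivatives of $Q$. In the last sum, the second maximum accounts for $\operatorname{div}G\nabla$. The first maximum accounts for the terms containing $\beta_0,\beta_1,\gamma,H,h$ and $m'$.

Introduce new weights $\Theta_X=\lambda^3/|\mu|$ and $\Theta_Y=\lambda^3$. They satisfy
$$\Theta_X\ge\Theta_Y\ge1,\qquad\Lambda_X=\xi\,\Theta_X,\qquad\frac{\Theta_X}{k\mu^2}=\xi^{-3},\qquad\frac{\Theta_X^2}{k^2\mu^2}=\mu^2\xi^{-6}\le\xi^{-3}.$$
Let $T_j=\max_{|I|\le j}N_\omega(v_I)/\Theta^I$. By (8) and (17),
$$T_j\le Ck^2+\frac CM\,T_j+C\xi^{-3}T_{j+2}\qquad(j\le3n-2).$$
By (15), $T_{3n}\le C(k\lambda)^A\xi^{3n}$. Absorb the middle term and iterate $n$ times, starting from $j=n$. The powers of $\xi$ cancel, and we get $T_n\le C^{n+1}(k\lambda)^A$. Since $|\mu|\ge W/2$, this proves (16).

The bound (16) also holds for $w=v-\chi u_0$. Solve $Pw=0$ for $w_{zz}$ and apply $Z^I$ with $|I|\le n-2$. This gives
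$$\|Z^Iw_{zz}\|_{L^2_t}\le Ck^2\sum_{J\subset I}c_{|J|}\max_{|K|\le2}\|Z^KZ^{I\setminus J}w\|_{H^1_t}.$$
By (8) and $k^{-1/3}\le W\le2$, the bound (16) therefore holds for $Z^Iw_z$ as well, with a larger $A$.

Finally, take $n=|I|+2$ and use $H^1_t\subset L^\infty$. In the Gevrey case $\lambda\le Cn^s$, so the resulting constants are admissible. Since $\theta\in[\pi/6,\pi/3]$ was arbitrary, Theorem B follows. ∎

## 5. The algorithm, and proof of Theorem A(a)

### 5.1 Definition

Take $\theta=\pi/4$. Choose integers $L\ge2$ and $p\ge\max(L,8)$ with $2^L\ge k$.

**Mesh.** Identify $\mathbb S$ with the surface of the cube $[-1,1]^d$ through $\omega=x/|x|$. Cut the faces by the planes $x_1=0$ and $x_1=\pm2^{-j}$, $1\le j\le L$. Cut the interval $0\le t\le L$ at
$$0,\ 2^{-L},\ 2^{1-L},\ \dots,\ \tfrac12,\ 1,\ 2,\ 3,\ \dots,\ L .$$
The product mesh is conforming and consists of $O(L^2)$ boxes. Each box has sides at least $2^{-L}$ and volume at least $4^{-L}$.

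**Space.** Put $\mathbf c(x)=0,\ 1,\ x$ in cases (D), (N), (M) respectively. Let $V_p$ consist of the functions
$$f_0(x,t)+\chi(t)\,\mathbf c(x)f_1(x).$$
Here $f_0$ and $f_1$ are continuous and piecewise polynomial of degree at most $p$ in each variable, $f_1$ is scalar, and $f_0$ vanishes at $t=0$ and for $t\ge L$. Then $V_p\subset V$ and $\dim V_p=O(L^2p^d)$.

**Discrete problem.** Define $a_p$ and $F_p$ by evaluating the integrals in $a$ and $F$, box by box, with the tensor Gauss rule that has $2p+2$ nodes in each direction. Find $v_p\in V_p$ such that
$$a_p(v_p,\psi)=F_p(\psi)\qquad(\psi\in V_p).$$
Output (3), with $w$ replaced by $w_p=v_p-\chi u_0$.

With the usual elementwise bases, assembly costs $O(L^2p^{3d})$ operations. Gaussian elimination costs $O(L^6p^{3d})$.

### 5.2 Error estimate

**Proposition 5.** *There are $A$ and an admissible sequence with the following property. Let $1\le n\le p/2$, and suppose that*
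$$\mathcal E:=(kp)^A\big(\mathsf C_np^{-n}+2^{-4L}\big)\le4^{-L}.$$
*Then $v_p$ exists, is unique, and satisfies $\|w-w_p\|_{W^{1,\infty}(\mathbb S\times(0,1))}\le4^L\mathcal E$.*

*Proof.* We enlarge $A$ and $\mathsf C_n$ in $\mathcal E$ finitely many times.

*Step 1: tangential derivatives on a box.* Let $\delta$ be the side of the box in the $x_1$ direction, with $\delta=1$ on the faces $x_1=\pm1$. On the box, $|x_1|\le2\delta$ and $W\ge c\delta$. For the boxes touching $x_1=0$, this uses $2^L\ge k$.

Put $\hat Z=\delta Z$ for type X and $\hat Z=Z$ for type Y. Theorem B gives $|\hat Z^Iw|\le\mathsf C_{|I|}k^A$. On functions homogeneous of degree zero,
$$\partial_i=|x|^{-2}\sum_jx_j(x_j\partial_i-x_i\partial_j).$$
When $i\ne1$, the only field of type X in this sum carries the factor $x_1$.

Let $\hat\partial$ denote derivatives after rescaling the box to unit size. It follows that each $\hat\partial_{x_i}$ is a combination of the $\hat Z$ and a term of order zero. The coefficients are holomorphic and uniformly bounded in a fixed complex neighbourhood of the rescaled box.

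Expand a product of $n$ such operators. By Cauchy's estimates on $n$ nested neighbourhoods, the coefficients of the words of length $j$ have total size at most $C^nn^{n-j}$. Hence, with a new admissible sequence,
$$|\hat\partial_x^{\,n}w|\le\mathsf C_nk^A\tag{18}$$
for every tangential derivative of order $n$.

*Step 2: normal derivatives.* Suppose the box does not touch $t=0$. Then its length in $t$ is at most its distance from $t=0$. Cauchy's estimate on discs of radius $t\sin(\pi/12)$ in $\mathcal S$ gives
$$|\hat\partial_t^{\,n}\hat\partial_x^{\,l}w|\le C^{n+1}n!\,k^A\qquad(l\le1).\tag{19}$$
If the box touches $t=0$, use $Pw=0$ to express $\partial_z^4w$ through tangential derivatives of $w$ and $w_z$. Theorem B then gives
$$|\hat\partial_t^{\,4}\hat\partial_x^{\,l}w|\le Ck^A2^{-4L}\qquad(l\le1).\tag{20}$$

*Step 3: approximation.* Let $I_p$ be interpolation of degree $p$ at the Chebyshev–Lobatto points. Its Lebesgue constant is $O(p)$. Jackson's theorem and Markov's inequality [5] therefore give
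$$\|g-I_pg\|_{C^1[-1,1]}\le Cp^4(C/p)^n\|g^{(n)}\|_\infty\qquad(1\le n\le p/2).\tag{21}$$
Let $\mathcal I$ be the elementwise tensor interpolant, which preserves continuity. With $t$ as the first variable, write
$$1-\mathcal I=\sum_jI_p^{(1)}\cdots I_p^{(j-1)}\big(1-I_p^{(j)}\big).$$
Apply (18)–(21), using order 4 for the $t$ variable on boxes touching $t=0$. The $C^1$ error on each rescaled box is at most $\mathcal E$. Since $\mathcal I$ reproduces $\chi u_0$, we get $\|v-\mathcal Iv\|_{W^{1,\infty}}\le2^L\mathcal E$ on $t\le L$.

We can write $v(x,0)=\mathbf c(x)f(x)$, where $f$ is $0$, $v(x,0)$ or $x\cdot v(x,0)/|x|^2$ in the three cases. This $f$ also satisfies (18). For $t\le L$, set
$$v_*=\mathcal Iv+\chi(t)\big(\mathbf c\,\mathcal If-\mathcal I(\mathbf cf)\big)-\chi(L-t)\,(\mathcal Iv)(\cdot,L),$$
and set $v_*=0$ for $t>L$. Then $v_*\in V_p$.

The second term is a difference of two interpolation errors. For the third term and the region $t>L$, use (1) and Theorem B. They bound $w$ and its first derivatives by $Ck^A2^{-4t}$ for $t\ge1$, once $k_0$ is large. Hence
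$$\|v-v_*\|_{W^{1,\infty}}+N(v-v_*)\le2^L\mathcal E.\tag{22}$$

*Step 4: quadrature.* Let $f\in V_p+\mathbb C\chi u_0$ and $\psi\in V_p$. On a box, each term of $a(f,\psi)$ has the form $\int g\,\pi_1\bar\pi_2\,dx\,dt$. Here $\pi_1,\pi_2$ are components of $f,\psi$ or of their first derivatives, so they have degree at most $p+1$ in each variable.

The coefficient $g$ is a polynomial of degree at most two in $k$. Its $n$-th derivatives in $(x,t)$ are bounded by $k^2\mathsf C_n$. By (21), there is a polynomial $g_p$ of degree $p$ in each variable with $\|g-g_p\|_\infty\le k^2p^A\mathsf C_np^{-n}$.

The Gauss rule has positive weights and is exact for $g_p\pi_1\bar\pi_2$, $|\pi_1|^2$ and $|\pi_2|^2$. So its error is at most $2\|g-g_p\|_\infty\|\pi_1\|_{L^2}\|\pi_2\|_{L^2}$. Boundary terms are treated in the same way, using (4). Summing over boxes gives
$$|(a-a_p)(f,\psi)|\le\mathcal E\,N(f)N(\psi),\qquad|(F-F_p)(\psi)|\le\mathcal E\,N(\psi).\tag{23}$$

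*Step 5: conclusion.* If $A$ in the hypothesis is large enough, the perturbation in (23) is less than half the coercivity constant of Lemma 2. Then $|a_p(f,f)|\ge cN(f)^2$ on $V_p$, so $v_p$ exists and is unique. For $\psi=v_p-v_*$,
$$a_p(\psi,\psi)=a(v-v_*,\psi)+(a-a_p)(v_*,\psi)+(F_p-F)(\psi).$$
Since $N(v_*)\le Ck^2$, Lemma 2, (22) and (23) give $N(\psi)\le2^L\mathcal E$.

A polynomial $\pi$ of degree $p+1$ in each variable on a box $B$ satisfies $\|\pi\|_\infty\le(p+2)^d|B|^{-1/2}\|\pi\|_{L^2(B)}$. Apply this to $\psi$ and its first derivatives, using $|B|\ge4^{-L}$. Together with (22), this proves the proposition. ∎

### 5.3 Choice of parameters

By (3), the error in $\mathcal D$ is at most $C4^L\mathcal E$.

In the Gevrey case, take $n=4L$ and $p=\lceil C_1L^{3s}\rceil$. For large $C_1$ we have $\mathsf C_np^{-n}\le2^{-4L}$, so the error is at most $C(kp)^A4^{-L}$. This is below $\varepsilon$ for $L=\lceil C_2\log(k/\varepsilon)\rceil$ with $C_2$ large. The counts in §5.1 now give those of Theorem A(a).

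In the smooth case, fix $0<\eta'\le1/A$. Take $n=\lceil4/\eta'\rceil$ and $p=\lceil2^{\eta'L}\rceil$. The error is at most $C_{\eta'}k^A2^{-L}$, so we can take $2^L=O_{\eta'}(k^A/\varepsilon)$. Since $A$ does not depend on $\eta'$, the cost is $O_\eta((k/\varepsilon)^\eta)$ when $\eta'$ is small enough. This proves Theorem A(a). ∎

## 6. The far field: proof of Theorem A(b)

Write $k(\alpha-\vartheta)=\kappa e$ with $\kappa\ge0$ and $|e|=1$. If $\kappa>0$, then $\alpha\cdot e=\kappa/(2k)$. We have
$$u^\infty(\vartheta)=\int_{\mathbb S}e^{i\kappa\Psi}g\,d\omega,\qquad\Psi=e\cdot y(\omega),\qquad g=-(w_z+ik\,\vartheta\cdot\omega\,w)\big|_{z=0}\det R .$$
Put $\varrho=\min(1,\kappa^{-1/2})$, $e_T=e-(e\cdot\omega)\omega$ and $r=|e_T|$. Let $\chi_1$ be the usual Gevrey-2 cutoff built from $\exp(-1/x)$, equal to 1 on $[-1,1]$ and supported in $[-4,4]$. Set $\chi_*=\chi_1(r^2/(p\varrho)^2)$. We may assume that $p$ exceeds a large constant.

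**Localization.** We claim that
$$\Big|\int_{\mathbb S}(1-\chi_*)e^{i\kappa\Psi}g\,d\omega\Big|\le k^A\mathsf C_np^{-n}.\tag{24}$$
If $p\varrho\ge1$, then $\chi_*=1$ and there is nothing to prove. Otherwise $\varrho=\kappa^{-1/2}$. Split the integral into $O(\varrho^{1-d})$ pieces by a Gevrey-2 partition of unity at scale $\varrho$. On the support of each piece, $r\asymp r_0$ for some $r_0\ge p\varrho$.

We have $\nabla\Psi=Re_T$ and $e_T=\sum_\Omega(e\cdot\Omega\omega)\Omega\omega$. Therefore
$$cr^2\le\sum_\Omega(e\cdot\Omega\omega)\,D_\Omega\Psi,\qquad|e\cdot\Omega\omega|\le r,\qquad|D_\Omega\Psi|\le Cr .$$
So some rotation field $D$ satisfies $|D\Psi|\ge cr_0$ throughout the piece.

Suppose that $W<\varrho$ at some point of the piece. At that point $|\mu|<\varrho$. Also $k^{-1}<\varrho^3$, so $\alpha\cdot e<\varrho$. The terms of type X in the sum above are then $O(\varrho r)=O(r^2/p)$, and $D$ can be chosen of type Y.

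Thus either $W\ge\varrho$ on the whole piece, or $D$ has type Y. In both cases Theorem B gives $|(\varrho D)^jg|\le\mathsf C_jk^A$ on the piece. The cutoffs and $r_0/D\Psi$ also have admissible bounds for their $\varrho D$-derivatives. Integrate by parts $n$ times, using
$$e^{i\kappa\Psi}=\frac1{i\kappa r_0\varrho}\cdot\frac{r_0}{D\Psi}\,\varrho De^{i\kappa\Psi},\qquad\kappa r_0\varrho\ge p .$$
Summing over the pieces gives (24).

**Quadrature.** In the remaining integral, replace $w$ by $w_p$. This changes it by at most $Ck4^L\mathcal E$.

The support of $\chi_*$ lies within distance $Cp\varrho$ of $\pm e$. Divide each side of each of the $O(L)$ surface cells into the least number of equal parts of length at most $\varrho/p$. In each cell, keep only the $O(p^{2(d-1)})$ sub-boxes that meet coordinate boxes of side $Cp\varrho$ around the two points representing $\pm e$.

On these sub-boxes, $\kappa|\nabla\Psi|\le Cp/\varrho$ and $\kappa\varrho^2\le1$. So, after rescaling a sub-box to unit size, $\chi_*e^{i\kappa\Psi}$ and the geometric factors have admissible derivative bounds. The functions $w_p$ and $\partial_zw_p$ are polynomials bounded by $Ck^A$. As in Step 4 above, the Gauss rule has total error at most $(kp)^A\mathsf C_np^{-n}$. It costs $O(Lp^{4d})$ operations.

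The parameters of §5.3, with larger constants, now give Theorem A(b). ∎

## 7. Uniformity in $k$: proof of Theorem A(c)

As in [2, 11], an asymptotic term removes the remaining dependence on $k$. Here the leading term suffices. Put $W_0=(\mu^2+k^{-2/3})^{1/2}$, and define the regularized Kirchhoff approximation
$$w_0=-\Big(\Pi u_0+\frac\mu{W_0}(1-\Pi)u_0\Big)e^{ikW_0z}.$$
Let $\mathcal D_0$ be given by (3) with $w_0$ in place of $w$. Estimates of the following kind are classical [21, 23]. We give a short proof covering all three cases.

**Lemma 6.** *For $k\ge k_0$, we have $\|\mathcal D-\mathcal D_0\|_{L^2(\Gamma)}\le Ck^{-1/6}\sqrt{\log k}$.*

*Proof.* For words of bounded length, $|D^IW_0|\le CW_0^{1-|I|}$. Hence $|Z^Iw_0|\le Ck^{|I|/3}e^{-ckW_0t}$. Moreover,
$$(-\partial_z^2-k^2\mu^2)w_0=k^{4/3}w_0,\qquad k^2t\,e^{-ckW_0t}\le Ck^{4/3}e^{-ckW_0t/2}.$$
It follows that $|Z^IPw_0|\le Ck^{4/3+|I|/3}e^{-ckW_0t}$ for $|I|\le2$. Since $\int_{\mathbb S}W_0^{-1}\le C\log k$,
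$$\|Z^IPw_0\|\le Ck^{2/3+|I|/3}B,\qquad B:=k^{1/6}\sqrt{\log k}.$$

Let $f=w-w_0$. Then $f\in V^\infty$, and (2) gives
$$(1-\Pi)(f_z+hf)=-h(1-\Pi)(u_0+w_0)\qquad\text{at }z=0 .$$
By (4) and (5), the functional $\mathcal F=a(f,\cdot)$ satisfies $\|\mathcal F^I\|_*\le CBk^{|I|/3}$ for $|I|\le2$. Lemma 3 with $n_*=2$ gives $N(f_I)\le CBk^{2|I|/3}$. By (4),
$$\|f(\cdot,0)\|_{L^2(\mathbb S)}+k^{-1}\|\nabla f(\cdot,0)\|_{L^2(\mathbb S)}\le Ck^{-1/3}B .$$
From $Pf=-Pw_0$ we get
$$\|f_{tt}\|\le C\Big(\|Pw_0\|+\|f_t\|+\sum_{|I|\le2}k^{2-|I|}\|f_I\|\Big)\le Ck^{4/3}B .$$
Therefore
$$k^{-1}\|f_t(\cdot,0)\|_{L^2(\mathbb S)}\le k^{-1}\big(2\|f_t\|\|f_{tt}\|\big)^{1/2}\le Ck^{-1/3}B .$$
The lemma follows from (3). ∎

By Lemma 6, there is $C_3$ such that $\mathcal D_0$ has $L^2$ error at most $\varepsilon$ whenever $k\ge C_3\varepsilon^{-7}$. In that range, output the explicit formula $\mathcal D_0$. Otherwise $k/\varepsilon\le C_3\varepsilon^{-8}$, and part (a) applies with a cost bounded in terms of $\varepsilon$ alone. This proves Theorem A(c), in both the Gevrey and the smooth case. ∎

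Lemma 6 also shows that $\|\mathcal D\|_{L^2(\Gamma)}\asymp1$ for large $k$. So Theorem A(c) holds for the relative error as well.

## References

1. T. Abboud, J.-C. Nédélec, B. Zhou, *Méthode des équations intégrales pour les hautes fréquences*, C. R. Acad. Sci. Paris 318 (1994).
2. A. Anand, Y. Boubendir, F. Ecevit, S. Lazergui, *Spectral Galerkin boundary element methods for high-frequency sound-hard scattering problems*, arXiv:2011.04133.
3. O. Bruno, C. Geuzaine, *An O(1) integration scheme for three-dimensional surface scattering problems*, J. Comput. Appl. Math. 204 (2007).
4. O. Bruno, C. Geuzaine, J. Monro, F. Reitich, *Prescribed error tolerances within fixed computational times for scattering problems of arbitrarily high frequency: the convex case*, Phil. Trans. R. Soc. A 362 (2004).
5. E. W. Cheney, *Introduction to Approximation Theory*, McGraw-Hill, 1966.
6. S. Chandler-Wilde, I. Graham, S. Langdon, E. Spence, *Numerical-asymptotic boundary integral methods in high-frequency acoustic scattering*, Acta Numerica 21 (2012).
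7. S. Chandler-Wilde, A. Moiola, E. Spence, V. Smyshlyaev, *High Frequency: Open Problem Session*, symposium on Mathematical and Computational Aspects of Maxwell's Equations, Durham, July 2016.
8. D. Colton, R. Kress, *Inverse Acoustic and Electromagnetic Scattering Theory*, Springer.
9. V. Domínguez, I. Graham, T. Kim, *Filon–Clenshaw–Curtis rules for highly oscillatory integrals with algebraic singularities and stationary points*, SIAM J. Numer. Anal. 51 (2013).
10. V. Domínguez, I. Graham, V. Smyshlyaev, *A hybrid numerical-asymptotic boundary integral method for high-frequency acoustic scattering*, Numer. Math. 106 (2007).
11. F. Ecevit, *Frequency independent solvability of surface scattering problems*, Turkish J. Math. 42 (2018).
12. F. Ecevit, H. Eruslu, *A Galerkin BEM for high-frequency scattering problems based on frequency dependent changes of variables*, arXiv:1609.02216.
13. F. Ecevit, H. Özen, *Frequency-adapted Galerkin boundary element methods for convex scattering problems*, Numer. Math. 135 (2017).
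14. J. Galkowski, M. Meliani, E. Spence, *The hp-FEM does not suffer from the pollution effect for piecewise-smooth Helmholtz problems with Gevrey regularity at boundaries*, arXiv:2607.16073.
15. M. Ganesh, S. Hawkins, *A fully discrete Galerkin method for high frequency exterior acoustic scattering in three dimensions*, J. Comput. Phys. 230 (2011).
16. E. Giladi, J. B. Keller, *A hybrid numerical asymptotic method for scattering problems*, J. Comput. Phys. 174 (2001).
17. T. Hargé, G. Lebeau, *Diffraction par un convexe*, Invent. Math. 118 (1994).
18. D. Hewett, S. Langdon, J. M. Melenk, *A high frequency hp boundary element method for scattering by convex polygons*, SIAM J. Numer. Anal. 51 (2013).
19. L. Jin, *Resonance-free region in scattering by a strictly convex obstacle*, arXiv:1208.5511.
20. G. Lebeau, *Régularité Gevrey 3 pour la diffraction*, Comm. Partial Differential Equations 9 (1984).
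21. R. Melrose, M. Taylor, *Near peak scattering and the corrected Kirchhoff approximation for a convex obstacle*, Adv. Math. 55 (1985).
22. J. Sjöstrand, M. Zworski, *The complex scaling method for scattering by strictly convex obstacles*, Ark. Mat. 33 (1995).
23. D. Yingst, *The Kirchhoff approximation for Maxwell's equation*, Indiana Univ. Math. J. 32 (1983).
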